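# The abelian/nonabelian correspondence for arbitrary principal bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P\to Y$ be a principal bundle over a smooth projective variety, with connected reductive group $G$, maximal torus $T$ and Weyl group $W$. We prove a Hori–Vafa formula that computes the big $J$-function of $Y$ from that of any smooth projective $W$-equivariant compactification of $P/T$. As a special case we obtain the abelian/nonabelian conjecture of Ciocan-Fontanine, Kim and Sabbah.

## 1. Introduction

Bertram, Ciocan-Fontanine and Kim [BCK1] proved the Hori–Vafa formula. It obtains the small $J$-function of $G(r,n)$ from that of $(\mathbb P^{n-1})^r$ by applying a Vandermonde operator, specializing the Novikov variables with a sign, and dividing by the Vandermonde class. Following [BCK2], Ciocan-Fontanine, Kim and Sabbah [CKS] conjectured an analogous relation between the big quantum cohomologies of smooth GIT quotients $X/\!/G$ and $X/\!/T$.

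To my knowledge, the best previous results are the following.

* The conjecture holds for type A flag varieties [CKS] and split type A flag bundles [CLS].
* Webb [We] proved the correspondence for quasimap $I$-functions. She deduced the conjecture for Fano quotients of vector spaces that carry a suitable torus action.
* Ciocan-Fontanine and Koto [CK] proved a mirror theorem for non-split type A flag bundles, and the full correspondence for trivial ones. They announce work of Koto extending the latter to all such bundles, and they treat the general statement as a conjecture.
* González and Woodward [GW] treat smooth projective $X$, allowing orbifold quotients. They compare the $J$-function of $X/\!/G$ with a twisted $J$-function of $X/\!/T$, after composing with quantum Kirwan maps and restricting to the span of Chern characters of algebraic equivariant bundles.

We prove the conjecture in general (Corollary B), with no positivity assumption, auxiliary torus action or algebraicity condition on cohomology. It follows from Theorem A, which needs no GIT presentation at all. We do not treat orbifolds, odd-degree insertions or higher genus.

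The proof has two parts. First, the degeneration formula shows that the statement does not depend on the compactification of $P/T$ (§4). Second, we prove it for a compactification that is a fibre bundle over $Y$ (§§5–7).

## 2. The results

### Conventions

We work over $\mathbb C$, in genus zero. As in [BCK1], we use even-degree cohomology. It is denoted $H(X)$, has complex coefficients, and carries the Poincaré pairing $(\ ,\ )$. Double brackets mean
$$\langle\!\langle\gamma_1,\dots,\gamma_l\rangle\!\rangle_\tau=\sum_{\beta,n}\frac{Q^\beta}{n!}\langle\gamma_1,\dots,\gamma_l,\tau,\dots,\tau\rangle_{0,l+n,\beta},$$
with unstable terms omitted. Define operators $M(\tau)$ and $S(\tau)$, and the big $J$-function, by
$$(M\gamma,\delta)=\langle\!\langle\gamma,\delta\rangle\!\rangle_\tau,\qquad (S\gamma,\delta)=(\gamma,\delta)+\Big\langle\!\!\Big\langle\gamma,\frac{\delta}{z-\psi}\Big\rangle\!\!\Big\rangle_\tau,\qquad J=S1 .$$
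They satisfy $\partial_xM=x\star_\tau$ and $z\partial_xS=S\circ(x\star_\tau)$.

### Models

Let $Y$ be a connected smooth projective variety and $P\to Y$ a principal $G$-bundle. Put $U=P/T$, with projection $\pi:U\to Y$. A **model** is a smooth projective variety $A$ with a $W$-action that contains $U$ equivariantly as a dense open subset. Since $U$ depends only on the adjoint group, we assume in the proofs that $G$ is adjoint.

Each root $\alpha$ gives a line bundle $L_\alpha$ on $U$. Let $N$ be the number of positive roots, and put
$$\Delta=\prod_{\alpha>0}c_1(L_\alpha),\qquad c=(-1)^N|W|.$$
By Leray–Hirsch, the invariant part of $H(U)$ is $\pi^*H(Y)$ and the anti-invariant part is $\Delta\,\pi^*H(Y)$. For $x\in H(A)^W$, define $\bar x\in H(Y)$ by $x|_U=\pi^*\bar x$.

Let $G_c\subset G$ be a maximal compact subgroup with maximal torus $T_c\subset T$. Then $G/T$ is a $G_c$-equivariant vector bundle over $G_c/T_c$ with fibre $\mathfrak g_c/\mathfrak t_c$. Its equivariant Thom class, suitably oriented, gives an anti-invariant class $\theta\in H_c^{2N}(U)$ whose image in $H(U)$ is $\Delta$. Localization at the $|W|$ fixed points gives $\int_{G/T}\theta^2=c$.

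Define maps $k:H(Y)\to H(A)$ and $\rho:H(A)\to H(Y)$ by
$$k(a)=k_a=\theta\,\pi^*a\ \ \text{(extended by zero)},\qquad (\gamma,k_a)=c\,(\rho(\gamma),a).$$
Then $\rho k=\mathrm{id}$, and $xk_a=k_{\bar xa}$ for invariant $x$. If $\gamma$ is anti-invariant, then $\gamma|_U=\Delta\,\pi^*\rho(\gamma)$.

### Novikov variables

The closure of the graph of $\pi$ is a correspondence between $A$ and $Y$. On cohomology it gives a right inverse to $x\mapsto\bar x$. On homology it gives a $W$-invariant map $p_A:H_2(A,\mathbb Z)\to H_2(Y,\mathbb Z)$, equal to $\pi_*$ on classes coming from $U$.

Let $\Gamma_A$ be the image of
$$H_2(A,\mathbb Z)\to H_2(Y,\mathbb Z)\times\big(H^2(A,\mathbb Q)^W\big)^*,\qquad \beta\mapsto[\beta]=(p_A\beta,\ x\mapsto x\cdot\beta).$$
We weight curves in $A$ by $Q^{[\beta]}$. The Novikov ring $\Lambda_A$ is the monoid ring of effective classes in $\Gamma_A$, completed by the degree against an invariant ample class.

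The fibres of $\pi$ are simply connected, so every $d\in H_2(Y,\mathbb Z)$ has a lift $\tilde d\in H_2(U,\mathbb Z)$. Two lifts differ by the image of an element of the coroot lattice $H_2(G/T,\mathbb Z)$. Hence
$$\iota(d)=[\tilde d]\in\Gamma_A,\qquad \varepsilon(d)=(-1)^{\sum_{\alpha>0}c_1(L_\alpha)\cdot\tilde d}$$
are well-defined homomorphisms, and $\iota$ is injective.

Every $G$-bundle on $\mathbb P^1$ reduces to $T$ [Gr], so rational curves in $Y$ lift to $U$. We can therefore regard the generating series of $Y$ as series over $\Lambda_A$, **weighting the class $d$ by $\varepsilon(d)Q^{\iota(d)}$**.

**Theorem A.** *Let $A$ be any model and let $\tau$ be the formal coordinate on $H(A)^W$. Define $\sigma=\sigma(\tau)\in H(Y)\otimes\Lambda_A[[\tau]]$ by*
$$c\,(\sigma,a)=\langle\!\langle k_1,k_a\rangle\!\rangle^A_\tau ,$$
*so that $\sigma\equiv\bar\tau \pmod Q$. Then*
$$M_A(\tau)\circ k=k\circ M_Y(\sigma),\tag{1}$$
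$$S_A(\tau)\circ k=k\circ S_Y(\sigma),\tag{2}$$
$$x\star_\tau k_a=k(\partial_x\sigma\star_\sigma a)\qquad\text{for } x\in H(A)^W.\tag{3}$$
*In particular, the following Hori–Vafa formula holds:*
$$(z\partial_\theta J_A)(\tau)=\theta\cdot\pi^*J_Y(\sigma(\tau)).\tag{4}$$

The map $\sigma$ is invertible on any subspace of $H(A)^W$ lifting $H(Y)$. Thus (4) determines the whole big $J$-function of $Y$.

For example, let $X$ be an irreducible projective $G$-variety, possibly singular, whose $G$-semistable locus is nonempty, smooth and acted on freely. Then Theorem A applies to $Y=X/\!/G$ and any projective equivariant resolution of $X/\!/T$ that is an isomorphism over $U$. No hypothesis on the $T$-action is needed.

The setting of [CKS, §3.1] is more restrictive. There $X$ is smooth and projective, and its $G$-unstable locus has codimension at least two. For both $G$ and $T$, all semistable points are stable with trivial stabilizer. One specializes the Novikov variables of $X/\!/T$ to those of $X/\!/G$ with the sign $\varepsilon$, and puts $\omega=c^{-1/2}\Delta$.

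**Corollary B (the conjecture of [CKS]).** *In this setting, fix a lifting $a\mapsto\tilde a$ of $H(X/\!/G)$ onto a subspace $L\subset H(X/\!/T)^W$. Let $\xi_a$ be the formal vector field on $L$ with $\xi_a\star_\tau\omega=\tilde a\,\omega$. Then $\partial_{\xi_a}\sigma=a$, and*
$$\xi_a\star_\tau\xi_b\star_\tau\omega=\widetilde{(a\star_{\sigma(\tau)}b)}\;\omega .$$
*So the change of variables $\sigma|_L$, including its constant term, identifies the Frobenius structure induced on $L$ with that of $X/\!/G$.*

*The same holds equivariantly for a commuting torus preserving the stable loci, if $H_2(X/\!/G,\mathbb Z)$ is torsion-free, as [CKS] assume.*

## 3. Reduction to two-point functions

Identity (1) is equivalent to
$$\langle\!\langle k_a,\gamma\rangle\!\rangle^A_\tau=c\,\langle\!\langle a,\rho(\gamma)\rangle\!\rangle^Y_{\sigma(\tau)}\qquad\text{for all }a\in H(Y),\ \gamma\in H(A).$$

**Lemma 1.** *For a given model, (1) implies (2), (3) and (4).*

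*Proof.* Differentiating (1) gives (3). Applying (2) to $1$ gives (4). It remains to prove (2).

Let $h$ be an invariant ample class, and let $\vartheta$ be the derivation $Q^g\mapsto(h\cdot g)Q^g$. The divisor equation gives
$$z\vartheta S_A=S_A\,(h+\vartheta M_A)-hS_A .$$
Since $h\cdot\iota(d)=\bar h\cdot d$, the chain rule gives the same equation for $S_Y(\sigma)$, $M_Y(\sigma)$ and $\bar h$. By (1), the difference $R=S_Ak-kS_Y(\sigma)$ therefore satisfies
$$z\vartheta R=R\big(\bar h+\vartheta[M_Y(\sigma)]\big)-hR .$$

Modulo $Q$ we have $R=e^{\tau/z}k-ke^{\bar\tau/z}=0$. A nonzero coefficient $R_g$ of least degree would satisfy $z(h\cdot g)R_g=R_g\bar h-hR_g$. This is impossible, because $h\cdot g>0$ and the right side is a nilpotent operator applied to $R_g$. ∎

## 4. Independence of the model

**Proposition 2.** *If (1) holds for one model of $(Y,P)$, then it holds for every model.*

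By equivariant weak factorization [AKMW, Theorem 0.3.1 and the following remarks], any two models are joined by a chain of models. Each step is a blow-up or blow-down with a smooth $W$-stable centre disjoint from $U$.

It therefore suffices to treat one blow-up $\varphi:\tilde A\to A$, with centre $Z$ of codimension at least two and exceptional divisor $E$. We may assume that $W$ permutes the components of $Z$ transitively.

We show that (1) for $A$ and (1) for $\tilde A$ are both equivalent to a single statement about the pair $(\tilde A,E)$. The triangularity argument in Step 2 is of the kind introduced in [MP] and [HLR].

Let $(A',Z')$ be either $(A,Z)$ or $(\tilde A,E)$. Let $i:Z'\to A'$ be the inclusion and $r$ its codimension. In both cases the blow-up of $Z'$ is a map $\varphi':\tilde A\to A'$ with exceptional divisor $E$. We suppress pullbacks from $A$. Note that $H(A')=H(A)+i_*H(Z')$, and that $\rho$ vanishes on $i_*H(Z')$.

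### Step 1: the degeneration formula

Let $u=(u_m)_{m\ge1}$, where $u_m\in H(E)$ stands for a relative insertion of contact order $m$. For $\tau\in H(A)$, not necessarily invariant, set
$$\Phi_a(\tau,u)=\sum_{\beta,n,l}\frac{Q^{[\varphi'_*\beta]}}{n!\,l!}\,\big\langle k_a,\tau^{\otimes n}\,\big|\,u^{\otimes l}\big\rangle^{(\tilde A,E)}_{\beta}.$$

In each term, $E\cdot\beta\ge0$ is the total contact order. If $h$ is ample on $A$, then $h-\epsilon E$ is ample on $\tilde A$ for small $\epsilon>0$. Hence, for either choice of $A'$, only finitely many $\beta$ occur below a given degree, and every nonzero $\beta$ that occurs has positive degree. In particular, each $Q$-coefficient of $\Phi_a$ is a polynomial in finitely many $u_m$.

Degenerate $A'$ to the normal cone of $Z'$. The special fibre is $\tilde A\cup_E\Pi$, where $\Pi=\mathbb P(N_{Z'}\oplus\mathcal O)$. Extend classes from $A$ by pullback. Extend $i_*\delta$ using the proper transform of $Z'\times\mathbb A^1$. Then $k_a$ vanishes on $\Pi$. The class $i_*\delta$ vanishes on $\tilde A$, and on $\Pi$ it is the push-forward of $\delta$ from the zero section.

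The degeneration formula [Li, AF] expresses a genus-zero descendant invariant of $A'$ as a sum over bipartite trees. The vertices carry relative invariants of $(\tilde A,E)$ or $(\Pi,E)$. An edge of contact order $m$ carries $m$ times the diagonal class of $E$.

Root each tree at the vertex carrying $k_a$. For $t=\sum_jt_j\psi^j\in H(Z')[\psi]$, we get
$$\langle\!\langle k_a\rangle\!\rangle^{A'}_{\tau+i_*t}=\Phi_a\big(\tau,u(\tau,t)\big).\tag{5}$$
Here $u_m(\tau,t)$ is the sum of the contributions of all branches that can be attached to the root by an edge of order $m$.

This sum is finite in each order in $Q$, $\tau$ and $t$. Indeed, the degree bounds the number of $\tilde A$-vertices and their contact orders. The class at a $\Pi$-vertex is determined by its contact orders and its projection to $Z'$.

The map $(\tau,t)\mapsto u(\tau,t)$ is $W$-equivariant. Its reduction $u^0$ modulo $Q$ counts branches consisting of a single $\Pi$-vertex in a fibre class.

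### Step 2: surjectivity

**Lemma 3.** *For every $m_0$, the derivative $\partial_tu^0$ at $\tau=t=0$ maps $H(Z')[\psi]$ onto $\bigoplus_{m\le m_0}H(E)$.*

*Proof.* The $m$-th component of the image of $\delta\psi^j$ is $\delta\,\ell_{j,m}$ for some class $\ell_{j,m}$ on $E$. A dimension count shows that $\ell_{j,m}$ has complex degree $j-r(m-1)$. So it vanishes for $j<r(m-1)$.

By the projective bundle theorem and triangularity, it suffices to show that $\ell_{r(m-1)+b,m}$ is nonzero on a fibre $\mathbb P^{r-1}$ of $E\to Z'$ for $0\le b<r$. This follows from the identity
$$\big\langle \mathrm{pt}\cdot\psi^{r(m-1)+b}\,\big|\,(m,\zeta^{r-1-b})\big\rangle^{(\mathbb P^r,\mathbb P^{r-1})}_m=\frac1{m^{b+1}\,((m-1)!)^r},\tag{6}$$
where $\zeta$ is the hyperplane class. These invariants also appear in [HLR]. We give a direct proof of (6).

Require the interior marking to map to $0\in\mathbb C^r$. Consider a connected component of the part of the curve that maps to the unexpanded $\mathbb P^r$. From each of its contact points, a path leads through the expanded levels to the unique relative marking. Since the genus is zero, there is only one such contact point. By stability, the interior marking therefore lies on a component of the form $y\mapsto a_1y+\dots+a_ey^e$, with $a_j\in\mathbb C^r$, $a_e\ne0$ and $e\le m$.

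The locus $e=m$ is the open substack $[\{a_m\neq0\}/\mathbb C^*]$, which is smooth of the expected dimension. The $(m-1)$-jet at the marking is a section of a bundle with Euler class $\prod_{j=1}^{m-1}(j\psi)^r$. It vanishes exactly where $e=m$ and $a_1=\dots=a_{m-1}=0$, and it does so transversally. This zero locus is a $\mu_m$-gerbe over $\mathbb P^{r-1}$ on which $m\psi=\zeta$. Integrating over it gives (6). ∎

We use Lemma 3 in the following form.

**Vanishing principle.** *Let $\Xi(\tau,u)$ be a series in invariant $(\tau,u)$ whose $Q$-coefficients are polynomial in $u$. If $\Xi(\tau,u(\tau,t))=0$ for all invariant $(\tau,t)$, then $\Xi=0$.*

*Suppose instead that $\Xi$ takes values in linear forms on the space of all $u$-directions, each coefficient involving finitely many $m$. Then it suffices to assume $\Xi(\tau,u(\tau,t))\circ\partial_tu=0$, where $\partial_t$ is taken in all directions.*

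To see this, let $\Xi_g$ be a nonzero coefficient of least degree. In the first case $\Xi_g(\tau,u^0(\tau,t))=0$. The same holds in the second case, by Lemma 3 and Nakayama's lemma.

The surjection of Lemma 3 is equivariant, so it remains surjective on invariants. Thus $(\tau,t)\mapsto(\tau,(u^0_m)_{m\le m_0})$ is a formal submersion of invariant loci. Since $\Xi_g$ is polynomial in $u$, it vanishes. This is a contradiction.

### Step 3: the relative statement

For invariant $(\tau,u)$, define $s(\tau,u)$ by $c\,(s,a)=\partial_{k_1}\Phi_a$. Consider the statement
$$d_u\Phi_a=0,\qquad \partial_\gamma\Phi_a=c\,\langle\!\langle a,\rho(\gamma)\rangle\!\rangle^Y_{s(\tau,u)}\quad\text{for all }\gamma\in H(A).\tag{R}$$
The derivatives are taken in all directions and then evaluated at invariant $(\tau,u)$. We claim that (R) is equivalent to (1) for $A'$.

Assume (R). Differentiate (5) in the directions $\gamma\in H(A)$ and $\delta\in H(Z')$, at invariant $\tau$ and $t=t_0$. This gives
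$$\langle\!\langle k_a,\gamma\rangle\!\rangle_{\tau+i_*t_0}=c\,\langle\!\langle a,\rho(\gamma)\rangle\!\rangle^Y_s,\qquad \langle\!\langle k_a,i_*\delta\rangle\!\rangle_{\tau+i_*t_0}=0 .$$
Taking $\gamma=k_1$ shows that $s=\sigma(\tau+i_*t_0)$. The classes $\tau+i_*t_0$ exhaust $H(A')^W$, so (1) holds for $A'$.

Conversely, assume (1) for $A'$. Then (2) holds by Lemma 1. We use the Dijkgraaf–Witten relation [DW, Gi]: two-point descendant functions at a descendant point $\mathbf t$ equal those at the primary point $\tau^\sharp$ defined by $(\tau^\sharp,\gamma)=\langle\!\langle1,\gamma\rangle\!\rangle_{\mathbf t}$.

If $\mathbf t=\tau+i_*t$ is invariant, then so is $\tau^\sharp$. Hence
$$\langle\!\langle k_a,\gamma\psi^j\rangle\!\rangle_{\mathbf t}=c\,\langle\!\langle a,\rho(\gamma)\psi^j\rangle\!\rangle^Y_{\sigma(\tau^\sharp)}.\tag{7}$$
The right side vanishes for $\gamma=i_*\delta$. Differentiating (5) in $t$ therefore gives $d_u\Phi_a\circ\partial_tu=0$. The vanishing principle yields $d_u\Phi_a=0$.

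Now differentiate (5) in the direction $\gamma\in H(A)$ and use (7). We obtain
$$(\partial_\gamma\Phi_a)(\tau,u(\tau,t))=c\,\langle\!\langle a,\rho(\gamma)\rangle\!\rangle^Y_{\sigma(\tau^\sharp)}.$$
Taking $\gamma=k_1$ gives $\sigma(\tau^\sharp)=s(\tau,u(\tau,t))$. A second use of the vanishing principle gives the rest of (R).

### Step 4: comparing the Novikov rings

The two versions of (R), for $A'=A$ and for $A'=\tilde A$, differ only in their Novikov weights.

The Gysin map $\varphi^!$ satisfies $p_{\tilde A}\varphi^!=p_A$ and $x\cdot\varphi^!\beta=\varphi_*x\cdot\beta$. So it induces an injection $\Gamma_A\to\Gamma_{\tilde A}$ compatible with $\iota$. All lines in the fibres of $E\to Z$ have the same class $e\in\Gamma_{\tilde A}$, and
$$[\beta]=\varphi^![\varphi_*\beta]-(E\cdot\beta)\,e .$$

Thus the substitution $Q^g\mapsto Q^{\varphi^!g}$, $u_m\mapsto Q^{-me}u_m$ turns the first version of (R) into the second. This substitution is multiplicative and injective on monomials. The two versions are therefore equivalent coefficient by coefficient. This proves Proposition 2. ∎

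## 5. A push-forward lemma

In this section $V$ is any connected smooth projective $G$-variety, and $B=P\times_GV$. Classes in $H_G(V)$ induce classes on $B$.

Fix classes $\ell_1,\dots,\ell_s\in H^2_G(V,\mathbb Q)$ whose span contains $c_1^G(T_V)$ and an ample class. A curve class $\beta$ on $B$ has *type* $(d,x)$ if it projects to $d\in H_2(Y,\mathbb Z)$ and $\ell_j\cdot\beta=x_j$ for all $j$. Then $w(x)=c_1(T_{B/Y})\cdot\beta$ is a linear function of $x$.

Let $\mu(d)\in\pi_1(G)=H_2(BG,\mathbb Z)$ be the topological type of $P$ on $d$. For $\gamma_1,\dots,\gamma_n\in H_G(V)$, define the *section number*
$$\nu(\mu,x;\gamma_1,\dots,\gamma_n)=\sum_{\beta\text{ of type }(1,x)}\langle\gamma_1\cdot[\text{fibre}],\dots,\gamma_n\cdot[\text{fibre}]\rangle_\beta .$$
It is computed on the $V$-bundle over $\mathbb P^1$ associated with a $G$-bundle of type $\mu$. All $G$-bundles of that type are deformation equivalent, so $\nu$ is well defined. By the divisor axiom, extra insertions $\gamma_j=1$ do not change it.

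The next lemma is a virtual push-forward statement in the spirit of [Ma2].

**Lemma 4.** *Suppose $d\ne0$ or $n\ge3$. Let $p:\overline M_{0,n}(B;d,x)\to\overline M_{0,n}(Y,d)$ be the projection from the space of maps of type $(d,x)$. Let $\gamma_1,\dots,\gamma_n\in H_G(V)$ have total complex degree $e$. Then*
$$p_*\Big(\prod_j\mathrm{ev}_j^*\gamma_j\cap[\overline M_{0,n}(B;d,x)]^{\rm vir}\Big)=\begin{cases}0,&e<\dim V+w(x),\\ \nu(\mu(d),x;\gamma_\bullet)\,[\overline M_{0,n}(Y,d)]^{\rm vir},&e=\dim V+w(x).\end{cases}$$

*Proof.* We embed $Y$ in a homogeneous variety over which $P$ extends. Choose a faithful representation $G\subset GL_q$. Choose an embedding $Y\subset\mathbb P^m$ such that $(P\times_G\mathbb C^q)(1)$ is generated by $b$ global sections. These data give a closed embedding of $Y$ in
$$\mathcal Y=\big((\mathbb C^{m+1}\smallsetminus0)\times\mathrm{Surj}(\mathbb C^b,\mathbb C^q)\big)/(\mathbb C^*\times G).$$
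The variety $\mathcal Y$ is quasi-projective and homogeneous under $GL_{m+1}\times GL_b$. It carries a $G$-bundle restricting to $P$. Let $\mathcal B\to\mathcal Y$ be the associated $V$-bundle.

Let $\mathcal M$ be the union of the components of the space of $n$-pointed genus-zero stable maps to $\mathcal Y$ that meet $\overline M_{0,n}(Y,d)$. Since $T_{\mathcal Y}$ is globally generated, $\mathcal M$ is smooth of the expected dimension, and maps with smooth domain are dense in it. Let $\mathcal M'$ be the space of stable maps to $\mathcal B$ with degrees $x$ lying over $\mathcal M$. We have a Cartesian square with proper vertical maps:
$$\begin{array}{ccc}\overline M_{0,n}(B;d,x)&\longrightarrow&\mathcal M'\\ \downarrow p&&\downarrow p'\\ \overline M_{0,n}(Y,d)&\xrightarrow{\ i\ }&\mathcal M .\end{array}$$

The normal bundle $\mathcal N$ of $Y\subset\mathcal Y$ is globally generated, and it pulls back to the normal bundle of $B\subset\mathcal B$. So the vector bundle with fibres $H^0(C,f^*\mathcal N)$ is a relative obstruction theory for both horizontal maps.

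Apply functoriality of virtual pullback [Ma1] to the two normal bundle sequences. It shows that $i^![\mathcal M]$ and $i^![\mathcal M']^{\rm vir}$ are the virtual classes of the left column. The operation $i^!$ also acts on Borel–Moore homology, where it commutes with proper push-forward and cap products [Kh]. It therefore suffices to compute
$$p'_*\Big(\prod_j\mathrm{ev}_j^*\gamma_j\cap[\mathcal M']^{\rm vir}\Big).$$

This class has complex dimension $\dim\mathcal M+\dim V+w(x)-e$. In the first case it vanishes. In the second case it is a combination of the fundamental classes of the components of $\mathcal M$.

To find a coefficient, restrict to a point $f:(\mathbb P^1,y_1,\dots,y_n)\to\mathcal Y$ of that component. The fibre of $p'$ consists of the stable maps to $f^*\mathcal B$ of type $(1,x)$ whose $j$-th marking lies over $y_j$. In both descriptions, the obstruction theory is the cohomology of the vertical tangent bundle, relative to the stack of prestable curves with a degree-one map to $(\mathbb P^1,y_\bullet)$. The coefficient is therefore the section number. ∎

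We need one nonvanishing result. It is the usual minimal-section argument for Seidel elements; compare [MT].

**Lemma 5.** *Let $V$ be the full flag variety of $G$, let the $\ell_j$ be a basis of $H^2_G(V,\mathbb Q)$, and let $\eta\in H^2_G(V,\mathbb Q)$ be ample. For every $\mu\in\pi_1(G)$ there is an $x$ such that $e=\dim V+w(x)\geq 0$ and $\nu(\mu,x;\eta^e)>0$.*

*Proof.* Represent $\mu$ by a coweight that is zero or minuscule, and take the corresponding split bundle on $\mathbb P^1$. The torus $T$ acts on the associated flag bundle. The normal bundle of each fixed section is a sum of line bundles of degrees $0$ and $\pm1$, so these sections are unobstructed.

Let $x$ be the degrees of a fixed section minimizing $\eta$. Let $\mathcal S$ be the space of unmarked stable maps of type $(1,x)$. By minimality, every fixed point of $\mathcal S$ is a fixed section with no vertical components.

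The locus of reducible or obstructed maps is closed, $T$-stable and without fixed points, so it is empty. Hence $\mathcal S$ is a nonempty smooth projective family of sections, of the expected dimension $e$. By the rigidity lemma, evaluation at a point of $\mathbb P^1$ is a finite map $\mathcal S\to V$. So $\nu=\int_{\mathcal S}\mathrm{ev}^*\eta^e>0$. ∎

## 6. The bundle model

Embed the affine variety $G/T$ as a closed subvariety of a representation of $G\times W$. Take its projective closure and resolve equivariantly. This gives a smooth projective $G\times W$-compactification $V$ of $G/T$, and $B=P\times_GV$ is a model. The class $\theta$ comes from $H_G(V)$, and $\dim V=2N$.

Let $D_1,\dots,D_s$ be the sums over $W$-orbits of the boundary divisors of $V$. We use the same names for the induced divisors on $B$. Since $H^2(G/T,\mathbb Q)^W=0$, the $D_j$ span $H^2_G(V,\mathbb Q)^W=H^2(V,\mathbb Q)^W$. So we may take $\ell_j=D_j$ in §5.

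The space $H^2(B)^W$ is spanned by $H^2(Y)$ and the $D_j$. Hence $[\beta]\in\Gamma_B$ is the same datum as the type $(d,x)$ of $\beta$, and $\iota(d)=(d,0)$.

**Proposition 6.**

(a) *If $\rho(\gamma)=0$ and $\tau$ is invariant, then $\langle\!\langle k_a,\gamma\rangle\!\rangle^B_\tau=0$.*

(b) *For every $d$, we have $\nu(\mu(d),0;\theta,\theta)=c\,\varepsilon(d)$.*

The proof uses a sign-reversing involution on torus-fixed maps. Cancellation by Weyl symmetry in localization sums was used for $G(2,n)$ in [Ta].

Suppose first that $P$ is *split*, meaning induced from a $T$-bundle. Then $T$ acts fibrewise on $B$, commuting with $W$, and $U^T=Y\times\{vT:v\in W\}$.

Lift $k_a$ to $H_T(B)$ using the equivariant Thom class. This lift is anti-invariant and vanishes on $B\smallsetminus U$. By equivariant formality, we can choose an invariant lift of $\tau$ and some lift of $\gamma$. Let $p_1,p_2$ be the markings carrying $k_a,\gamma$.

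**Lemma 7.** *Let $P$ be split, let $\gamma$ be any class, and fix $g\in\Gamma_B$. Apply virtual localization [GP] to $\sum_{[\beta]=g}\langle k_a,\gamma,\tau,\dots,\tau\rangle_\beta$. The fixed maps whose chain of components from $p_1$ to $p_2$ is not mapped into $U^T$ contribute zero in total.*

*Proof.* We first describe the one-dimensional orbit closures in $V$ through a point $vT$. The tangent weights at $vT$ are the roots. So such a curve is fixed pointwise by $T'=(\ker\alpha)^\circ$ for some root $\alpha$.

Let $G_\alpha$ be the centralizer of $T'$, and let $\Sigma$ be the component of $V^{T'}$ through $vT$. It is a smooth projective surface with open orbit
$$G_\alpha vT/T\cong(\mathbb P^1\times\mathbb P^1)\smallsetminus\text{diagonal}.$$
The equivariant birational map $\mathbb P^1\times\mathbb P^1\dashrightarrow\Sigma$ has no indeterminacy, because $G_\alpha$ has no fixed point on the source. It contracts no curve, because the source has no negative curve. So $\Sigma=\mathbb P^1\times\mathbb P^1$. The reflection $\mathsf r=v^{-1}s_\alpha v\in W$ acts on $\Sigma$ by exchanging the factors.

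Our curve is one of the two rulings through $vT$. Its other fixed point $o$ lies on the diagonal, so **$\mathsf r$ fixes $o$**. Moreover, the only tangent weights of $V$ at $o$ that are multiples of $\alpha$ are the two equal nonzero weights of $T_o\Sigma$.

Now consider a fixed map as in the statement. We may assume that $p_1$ maps to $U^T$, since otherwise $k_a$ restricts to zero. Take the first component of the chain that does not map into $U^T$. It covers one of the rulings just described, and its far end $y$ maps to $Y\times\{o\}$.

Cut the curve at $y$ into $C'\ni p_1$ and $C''$. If $y=p_2$, then $C''$ is empty. If $y$ is a node, its smoothing parameter has nonzero weight, by our description of the weights at $o$. So this decomposition persists over the whole connected component of the fixed locus.

The localization contribution then factors in the standard way. It is the contribution of $C'$ times that of $C''$, glued along the diagonal of $Y\times\{o\}$, with the node factor
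$$\frac{e_T(N_{Y\times\{o\}/B})}{-\psi'_y-\psi''_y}.$$

Apply $\mathsf r$ to the map on $C'$ and leave $C''$ unchanged. Since $\mathsf r$ fixes $Y\times\{o\}$ pointwise, the result is again a fixed stable map. This operation is an involution on the fixed loci under consideration. It exchanges the two rulings through $o$.

The involution preserves the class $[\beta]$, the obstruction theory of $C'$, the class $\psi'_y$, the evaluation at $y$ and all insertions of $\tau$. It changes the sign of $k_a$. The contributions therefore cancel in pairs. ∎

*Proof of Proposition 6(a) for split $P$.* By $W$-symmetry only the anti-invariant part of $\gamma$ contributes. So assume that $\gamma$ is anti-invariant. Then $\gamma|_U=0$.

Take an anti-invariant equivariant lift of $\gamma$. Its restriction to $U$ is $\Delta\,\pi^*b$, where $b\in H_T(Y)$ has nonequivariant limit zero. Subtracting $\theta\,\pi^*b$ gives a lift that vanishes on $U$. For this lift, the fixed maps remaining in Lemma 7 also contribute zero, because they send $p_2$ into $U$.

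*Proof of (b).* Take the base $\mathbb P^1$, with a split bundle of type $\mu(d)$. Apply Lemma 7 to $\langle k_{\rm pt},k_{\rm pt}\rangle$ in type $(1,0)$, and consider the remaining fixed components.

If the horizontal component of the curve is not in $U^T$, then it is not on the chain. Both markings then have the same image in $\mathbb P^1$, and the contribution vanishes since $\mathrm{pt}^2=0$.

Otherwise the horizontal component is one of the $|W|$ fixed sections in $U$. These have $x=0$. Some combination of the $D_j$ is ample on $V$, so there are no nonconstant vertical components.

The normal bundle of such a section is $\bigoplus_\alpha\mathcal O(m_\alpha)$, where the $\alpha$-summand has weight $\alpha$ and $m_{-\alpha}=-m_\alpha$. Also $(-1)^{\sum_{\alpha>0}m_\alpha}=\varepsilon(d)$. So each section contributes
$$\prod_{\alpha>0}\frac{\alpha^2}{\alpha^{1+m_\alpha}(-\alpha)^{1-m_\alpha}}=(-1)^N\varepsilon(d).$$
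The total is $c\,\varepsilon(d)$.

*Proof of (a) in general.* Again we may assume $\gamma|_U=0$. Let $F\to Y$ be the full flag bundle of $P$, and put $B_F=B\times_YF$.

The pullback of $P$ to $F$ reduces to a Borel subgroup. Conjugation by a regular dominant cocharacter deforms it, over $\mathbb A^1$, to a split bundle. This deformation identifies the classes, curve types and $W$-actions involved. By deformation invariance, (a) holds for $B_F\to F$.

Fix $(d,x)$. Apply Lemmas 4 and 5 to the flag bundle $B_F\to B$. They give flag degrees $x'$, an exponent $e$ and a number $\nu>0$, all depending only on $\mu(d)$, such that
$$\nu\sum_{\beta\text{ of type }(d,x)}\langle k_a,\gamma,\tau,\dots,\tau\rangle^B_\beta=\sum_{\hat\beta}\langle k_{a\eta^e},\gamma,\tau,\dots,\tau\rangle^{B_F}_{\hat\beta}.$$
Here $\hat\beta$ runs over the classes with image $d$ in $Y$, boundary degrees $x$ and flag degrees $x'$. These conditions depend only on $[\hat\beta]\in\Gamma_{B_F}$. So the right side vanishes by (a) for $B_F$. ∎

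## 7. Proof of Theorem A

By Lemma 1 and Proposition 2, it suffices to prove (1) for $B$.

By Proposition 6(a), $M_B(\tau)$ preserves $k(H(Y))=(\ker\rho)^\perp$ for invariant $\tau$. Write
$$M_B(\tau)\circ k=k\circ\mathsf M(\tau),\qquad \mathsf M\in\mathrm{End}(H(Y))\otimes\Lambda_B[[\tau]].$$
Then $\sigma=\mathsf M1$. We must show that $\mathsf M=M_Y(\sigma)$.

**Step 1: $\mathsf M$ depends only on $\sigma$.** This is a version of the standard universality argument for Frobenius structures; compare [HM].

Write $\tau=\pi^*\bar\tau+\tau'$ with $\tau'|_U=0$. Since $\sigma\equiv\bar\tau\pmod Q$, the pair $(\sigma,\tau')$ is a formal coordinate system. The first derivatives of $\mathsf M$ commute with one another, because they are restrictions of quantum multiplication operators.

Let $\xi$ be a coordinate vector field in a $\tau'$-direction, and let $\partial_a$ be the one in the $\sigma$-direction $a$. Then $(\xi\mathsf M)1=0$ and $(\partial_a\mathsf M)1=a$. So
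$$(\xi\mathsf M)a=(\xi\mathsf M)(\partial_a\mathsf M)1=(\partial_a\mathsf M)(\xi\mathsf M)1=0 .$$
Thus $\mathsf M=\mathsf H(\sigma)$ for a power series $\mathsf H$ over $\Lambda_B$. The string equation gives
$$\mathsf H(\sigma+\lambda1)=\mathsf H(\sigma)+\lambda\,\mathrm{id}.\tag{8}$$

**Step 2: $\mathsf H$ involves only the monomials $Q^{(d,0)}$.** Let $\vartheta_j$ be the derivation $Q^{(d,x)}\mapsto x_jQ^{(d,x)}$. Since $D_jk_a=0$, the divisor equation says that $\partial_{D_j}-\vartheta_j$ annihilates $\mathsf M$. It therefore also annihilates $\sigma$. Applying it to $\mathsf M=\mathsf H(\sigma)$ gives $(\vartheta_j\mathsf H)(\sigma)=0$ for every $j$, as required.

**Step 3: computing $\mathsf H$.** Restrict to $\tau\in\pi^*H(Y)$. Call $w(x)$ the *weight* of $Q^{(d,x)}$.

Apply Lemma 4 with insertions $\theta,\theta,1,\dots,1$, whose total degree is $2N=\dim V$. For $(d,n)\ne(0,0)$ it gives
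$$\sum_{\beta\text{ of type }(d,x)}\langle k_a,k_b,\tau^{\otimes n}\rangle^B_\beta=\begin{cases}0,&w(x)>0,\\ \nu(\mu(d),x;\theta,\theta)\,\langle a,b,\tau^{\otimes n}\rangle^Y_d,&w(x)=0.\end{cases}\tag{9}$$

For $(d,n)=(0,0)$ the curves are vertical. The left side is then $\int_Yab\,\chi_x(P)$, where $\chi_x\in H^{2(1-w(x))}(BG)$ is the equivariant invariant $\langle\theta,\theta\rangle$ of $V$ in degrees $x$. This class vanishes for $w(x)>1$ and is a scalar for $w(x)=1$. It also vanishes for $w(x)=0$, because $G$ is semisimple and so $H^2(BG)=0$.

Consequently
$$\mathsf M=\lambda\,\mathrm{id}+\mathsf M_{\le0},$$
where $\lambda$ is a scalar series of weight one and $\mathsf M_{\le0}$ involves only weights $\le0$. By (8),
$$\mathsf M_{\le0}=\mathsf H(\mathsf M_{\le0}1).$$

On series of weights $\le0$, taking the weight-zero part is a continuous ring homomorphism. By Step 2 it fixes the coefficients of $\mathsf H$. So the weight-zero part $\mathsf M_0$, which is given by (9), satisfies
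$$\mathsf M_0=\mathsf H(\mathsf M_01).$$

We claim that $\mathsf M_01=\tau$. By (9) and the fundamental class axiom on $Y$, only terms with $d=0$ and $n=1$ contribute. On a vertical curve all markings have the same image in $Y$, so
$$\langle k_1,k_b,\tau\rangle_\beta=\langle k_1,k_{b\tau},1\rangle_\beta .$$
This vanishes for $\beta\neq0$ and equals $c\,(\tau,b)$ for $\beta=0$. The claim follows.

Hence $\mathsf H(\tau)=\mathsf M_0(\tau)$. By Step 2, only the terms with $x=0$ survive. Now (9) and Proposition 6(b) give
$$(\mathsf H(\tau)a,b)=\sum_{d,n}\frac{\varepsilon(d)\,Q^{\iota(d)}}{n!}\langle a,b,\tau^{\otimes n}\rangle^Y_d=(M_Y(\tau)a,b).$$
This proves (1) for $B$, and with it Theorem A. ∎

## 8. GIT quotients

*Proof of Corollary B.* Take $Y=X/\!/G$, $P=X^s(G)$ and $A=X/\!/T$.

We use two classical facts recalled in [CKS, §3.1]. Every anti-invariant class on $A$ has the form $x\Delta$ with $x$ invariant, and $x\Delta=0$ exactly when $\bar x=0$. So restriction to $U$ is injective on anti-invariant classes. It follows that $k_a=\tilde a\Delta$.

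Since $A\smallsetminus U$ has codimension at least two, $H_2(U,\mathbb Z)\to H_2(A,\mathbb Z)$ is onto. So $\iota$ identifies $H_2(Y,\mathbb Z)$ with $\Gamma_A$. The substitution $Q^d\mapsto\varepsilon(d)Q^d$ moves the sign to the abelian side, as in [CKS].

By (3), $\xi\star_\tau\Delta=k(\partial_\xi\sigma)$. Hence $\partial_{\xi_a}\sigma=a$. A second use of (3) gives
$$\xi_a\star_\tau\xi_b\star_\tau\Delta=k(a\star_\sigma b).$$
The metrics agree because $(\tilde a\omega,\tilde b\omega)=(a,b)$.

Now let a torus $(\mathbb C^*)^l$ act as in the statement. Apply Theorem A to the finite-dimensional Borel constructions $Y_m$, $P_m$ and $A_m$ over $(\mathbb P^m)^l$. Then set to zero all Novikov monomials whose class has nonzero image in $(\mathbb P^m)^l$.

The torsion-free group $H_2(Y,\mathbb Z)$ embeds in $H_2(Y_m,\mathbb Z)$, by equivariant formality. The genus-zero invariants in fibre classes recover the equivariant invariants modulo the $(m+1)$-st powers of the equivariant parameters. Letting $m\to\infty$ gives (1)–(4) equivariantly, and the argument above applies unchanged. ∎

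**The original formula.** Take $Y=G(r,n)$ with $0<r<n$, let $P$ be the frame bundle of the tautological subbundle, and let $A=(\mathbb P^{n-1})^r$, with hyperplane classes $x_i$. Then $k_1=\prod_{i<j}(x_i-x_j)$ and $\varepsilon(d)=(-1)^{(r-1)d}$.

For $\tau=t\sum x_i$, the dimension axiom gives $\sigma=\bar\tau$. Each $x_i$ occurs in $k_1$ to a power less than $n$. So on $H^2(A)$ we have
$$z\partial_\theta J_A=\prod_{i<j}(z\partial_{t_i}-z\partial_{t_j})J_A.$$
Thus (4), restricted to this line, is the main theorem of [BCK1].

## References

[AF] D. Abramovich, B. Fantechi, *Orbifold techniques in degeneration formulas*, Ann. Sc. Norm. Super. Pisa 16 (2016).

[AKMW] D. Abramovich, K. Karu, K. Matsuki, J. Włodarczyk, *Torification and factorization of birational maps*, J. Amer. Math. Soc. 15 (2002).

[BCK1] A. Bertram, I. Ciocan-Fontanine, B. Kim, *Two proofs of a conjecture of Hori and Vafa*, Duke Math. J. 126 (2005).

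[BCK2] A. Bertram, I. Ciocan-Fontanine, B. Kim, *Gromov–Witten invariants for abelian and nonabelian quotients*, J. Algebraic Geom. 17 (2008).

[CK] I. Ciocan-Fontanine, Y. Koto, *A mirror theorem for partial flag bundles*, arXiv:2602.09602.

[CKS] I. Ciocan-Fontanine, B. Kim, C. Sabbah, *The abelian/nonabelian correspondence and Frobenius manifolds*, Invent. Math. 171 (2008).

[CLS] T. Coates, W. Lutz, Q. Shafi, *The Abelian/non-Abelian correspondence and Gromov–Witten invariants of blow-ups*, arXiv:2108.10922.

[DW] R. Dijkgraaf, E. Witten, *Mean field theory, topological field theory, and multi-matrix models*, Nuclear Phys. B 342 (1990).

[Gi] A. Givental, *Symplectic geometry of Frobenius structures*, in Frobenius Manifolds, Vieweg, 2004.

[GP] T. Graber, R. Pandharipande, *Localization of virtual classes*, Invent. Math. 135 (1999).

[Gr] A. Grothendieck, *Sur la classification des fibrés holomorphes sur la sphère de Riemann*, Amer. J. Math. 79 (1957).

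[GW] E. González, C. Woodward, *Quantum Witten localization and abelianization for qde solutions*, arXiv:0811.3358.

[HLR] J. Hu, T.-J. Li, Y. Ruan, *Birational cobordism invariance of uniruled symplectic manifolds*, Invent. Math. 172 (2008).

[HM] C. Hertling, Yu. Manin, *Unfoldings of meromorphic connections and a construction of Frobenius manifolds*, in Frobenius Manifolds, Vieweg, 2004.

[Kh] A. Khan, *Virtual fundamental classes of derived stacks I*, arXiv:1909.01332.

[Li] J. Li, *A degeneration formula of GW-invariants*, J. Differential Geom. 60 (2002).

[Ma1] C. Manolache, *Virtual pull-backs*, J. Algebraic Geom. 21 (2012).

[Ma2] C. Manolache, *Virtual push-forwards*, Geom. Topol. 16 (2012).

[MP] D. Maulik, R. Pandharipande, *A topological view of Gromov–Witten theory*, Topology 45 (2006).

[MT] D. McDuff, S. Tolman, *Topological properties of Hamiltonian circle actions*, Int. Math. Res. Pap. (2006).

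[Ta] K. Taipale, *A combinatorial case of the abelian-nonabelian correspondence*, arXiv:1101.1548.

[We] R. Webb, *The abelian-nonabelian correspondence for I-functions*, arXiv:1804.07786.
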